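\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bE}{\mathbf{E}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{When does the Lang--Weil estimate hold for $A_g(\mathbb{F}_p)$?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}

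\section{Introduction}

Let $A(p,g)$ be the number of isomorphism classes of $g$-dimensional principally polarized abelian varieties (ppavs) over the prime field $\FF_p$. Their moduli stack $A_g$ has dimension $d=g(g+1)/2$. \emph{For which pairs $(p,g)$ does the dimension of $A_g$ predict the size of $A(p,g)$?}

For fixed $g$ and growing $p$, the Lang--Weil estimate gives $A(p,g)\sim 2p^d$, where the $2$ comes from the automorphism $-1$. For fixed $p$ and growing $g$, Lipnowski and Tsimerman \cite{LT} found that this prediction fails badly. They had set out to prove cancellation in the Lefschetz trace formula for $A_g$. They discovered instead that the polarizations on a power of one elliptic curve already force $\log A(p,g)\gg g^2\log g$. Their matching upper bound, and their description of a typical ppav, depend on a conjecture about polarizations.

We locate the boundary between these two behaviours. Put
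$$\kappa=\frac{1}{\pi e^{3/2}},\qquad\text{so that }\kappa^{-2}=198.2\ldots$$

\begin{thm}\label{threshold}
Fix $0<\epsilon<1$ and let $g\to\infty$. The following hold uniformly in the prime $p$.
\begin{itemize}
\item[(1)] If $p\ge(1+\epsilon)\kappa^2g^2$, then
$$A(p,g)=(2+o(1))\,p^{g(g+1)/2},$$
and almost all ppavs are simple and ordinary.
\item[(2)] If $p\le(1-\epsilon)\kappa^2g^2$, then $A(p,g)\ge e^{\epsilon g^2/5}p^{g(g+1)/2}$. Almost all ppavs have an isogeny factor of dimension $g-O(1)$ which is a power of an elliptic curve, or a power of the surface with Weil polynomial $(T^2-p)^2$.
\end{itemize}
\end{thm}

So the cancellation sought in \cite{LT} does take place, as soon as $p$ passes $\kappa^2g^2$. There the error term in the Weil bound still exceeds the main term by a factor of at least $\exp((\frac12+o(1))g^2\log g)$; see \S\ref{weil}. We also determine the size of $A(p,g)$ for all $p$ and $g$ at once.

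\begin{thm}\label{uniform}
For every prime $p$ and every $g\ge1$,
$$\log A(p,g)=\frac{g^2}{2}\log\max\{p,\ \kappa g\sqrt p\}+O(g\log gp),$$
with an absolute implied constant.
\end{thm}

For fixed $p$ this confirms, unconditionally, the order of magnitude expected in \cite{LT}.\footnote{The leading term is $\frac12g^2\log g$. The first arXiv version of \cite{LT} omits the factor $\frac12$ when evaluating the mass formula.}

Our starting point is Kottwitz's formula for the size of an isogeny class \cite{Kot90}, written as a product of local densities as in Gekeler \cite{Ge} and Achter--Altu\u{g}--Garcia--Gordon \cite{AAGG}. The work closest to ours in method is that of Ma and Yap \cite{MY}, who average this product over Weil polynomials for fixed $g$ and $p\to\infty$. For fixed $p$, Lee \cite{Lee} corrected and improved the count of unpolarized varieties in \cite{LT}.

To let $g$ grow we need to bound the local densities, which are normalized orbital integrals on $GSp_{2g}(\QQ_\ell)$, uniformly in the rank. The general bounds in \cite{ST,Tsai} grow much too quickly with $g$, and the lattice counts of \cite{LT,Lee}, which build on Yun \cite{Yun}, lose powers of the discriminant. Theorem \ref{local} shows that these densities are at most $e^{O(g)}$. Its proof perturbs Frobenius by a random transvection, somewhat as in the Gelfand--Tsetlin construction, and then applies Serre's mass formula for local fields.

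We treat only prime fields. We make no progress on the corresponding question of de Jong and Katz for curves, which also motivated \cite{LT}.

Section 1 compares Theorem \ref{threshold} with the Weil bound. Section 2 sets up the mass formula, and Section 3 bounds its local factors. Section 4 sums over all factorization types of the Weil polynomial. Section 5 gives an asymptotic formula for the contribution of irreducible Weil polynomials, and Section 6 deduces the two theorems.

Throughout, $\ell$ is a prime, possibly equal to $p$, and $\Lambda=g^2\log p$. The letters $C,c$ denote positive absolute constants which may change from line to line. Both theorems are trivial for bounded $g$, so we assume that $g$ is large.

\section{What the Weil bound cannot see}\label{weil}

This section is not needed later. Put $b_i=\dim H^i_c(A_g,\QQ)$; by \cite{FC} these are also the $\ell$-adic Betti numbers in every characteristic. The Weil bound says that the number of $\FF_q$-points of $A_g$, weighted by $1/\#\Aut$, is $q^d$ up to a relative error of at most
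$$\mathcal E(q)=\sum_{i<2d}b_iq^{i/2-d}.$$
This is a decreasing function of $q$. Given $p$, choose a prime $\ell$ with $p\le\ell^2\le4p$. The superspecial ppavs in characteristic $\ell$ are defined over $\FF_{\ell^2}$, and by \cite{Ek} their mass is
$$2^{-g}\prod_{i=1}^g|\zeta(1-2i)|\,(\ell^i+(-1)^i)=(\kappa g)^{g^2}\ell^{d}e^{O(g\log g)}.$$
Therefore
$$1+\mathcal E(p)\ \ge\ 1+\mathcal E(\ell^2)\ \ge\ \Big(\frac{\kappa^4g^4}{4p}\Big)^{g^2/4}e^{-O(g\log gp)}.$$
Thus even exact knowledge of the Betti numbers cannot give the Lang--Weil estimate for $p<cg^4$. The same computation shows that Theorem \ref{threshold}(1) becomes false if $p$ is replaced by the square of a prime.

\section{The mass of an isogeny class}

\subsection{Weil polynomials}
Let $\cW_g$ be the set of monic $f\in\ZZ[x]$ of degree $g$ with all roots in $[-2\sqrt p,2\sqrt p]$. The Frobenius of a $g$-dimensional abelian variety over $\FF_p$ has characteristic polynomial $T^gf(T+p/T)$ for some $f\in\cW_g$. Let $N(f)$ be the number of ppavs belonging to $f$.

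Write $f=x^g+c_1x^{g-1}+\cdots+c_g$, with roots $2\sqrt p\cos\theta_i$, and put $t_k=\sum_i2\cos k\theta_i$. Newton's identities give
\begin{equation}\label{newton}
t_k=-kp^{-k/2}c_k+(\text{a function of }c_1,\dots,c_{k-1}).
\end{equation}
So $c_k$ lies in a run of $\lfloor4gp^{k/2}/k\rfloor+1$ consecutive integers determined by the earlier coefficients. These conditions define a set $\mathcal B\supset\cW_g$, and
\begin{equation}\label{count}
\#\cW_g\le\#\mathcal B\le C^gp^{g(g+1)/4}.
\end{equation}

Put $D=x^2-4p$, and call its roots \emph{edge roots}. A monic polynomial is \emph{regular} if it is squarefree and prime to $D$. If $f$ has distinct roots $x_i$ with multiplicities $n_i$, then for any absolute value we set
$$\cD(f)=\prod_{i<j}|x_i-x_j|^{n_in_j}\prod_{x_i\text{ not edge}}|D(x_i)|^{n_i(n_i+1)/4}\prod_{x_i\text{ edge}}|p|^{n_i(n_i+1)/4}.$$
For $f\in\ZZ[x]$ this satisfies the product formula.

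\subsection{Local densities}
Let $f\in\ZZ_\ell[x]$ be monic of degree $m$. Consider pairs $(M,F)$, where $M$ is a $\ZZ_\ell$-lattice with a perfect alternating form $[\,,]$, and $F$ is a semisimple endomorphism with $[Fu,Fv]=p[u,v]$ and characteristic polynomial $T^mf(T+p/T)$. The adjoint of $F$ is $\bar F=pF^{-1}$. So $M$ is a module over
$$\cR=\ZZ_\ell[F,\bar F]/(F\bar F-p),$$
in which we put $x=F+\bar F$.

Let $G$ be the centralizer of $F$ in $Sp(M\otimes\QQ_\ell)$. Over $\overline\QQ_\ell$ it has a factor $Sp_{2n_i}$ for each edge root and a factor $GL_{n_i}$ for each other root. We give $G(\QQ_\ell)$ the measure attached to the product of the Chevalley volume forms of these factors, and define
$$\nu_\ell(f)=\cD_\ell(f)\sum_{(M,F)/\cong}\frac1{\vol\Aut(M,F)}.$$
The sum is a sum of orbital integrals of the indicator function of the integral matrices. The factor $\cD_\ell(f)$ is $|p|_\ell^{m(m+1)/4}$ times the square root of the Weyl discriminant. We use four standard facts.

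\begin{itemize}
\item[(L1)] By Hensel's lemma, $f=\prod f_\m$ over the maximal ideals $\m=(\ell,P)$ of $\ZZ_\ell[x]$. Here $f_\m$ is \emph{$\m$-primary}, meaning that it is monic and reduces to a power of $P$. Lattices split accordingly, so $\nu_\ell(f)=\prod\nu_\ell(f_\m)$.

\item[(L2)] Let $f=h^n$ with $h\equiv P$ mod $\ell$. In each of the following cases there is a single pair $(M,F)$, and its automorphism group is hyperspecial. If $D\notin\m$, then
$$\nu_\ell(f)=\prod_{j\le n}(1-\chi(\m)^jN\m^{-j})^{-1},$$
where $\chi(\m)=\pm1$ according as $T^2-xT+p$ splits modulo $\m$ or not. If $h\mid D$ and $\ell\nmid2p$, then $\nu_\ell(f)=\prod_{j\le n}(1-N\m^{-2j})^{-1}$. We set $\chi(\m)=0$ when $D\in\m$.

\item[(L3)] On regular polynomials of a given degree, $\nu_\ell$ is locally constant and bounded \cite[Theorem 14]{HC}. For fixed $\ell$ this is uniform in $p$, because rescaling $F$ changes $p$ by the square of any unit. For $\ell\ne p$ we have $\int\nu_\ell(f)\,df=1$, where $df$ is Haar measure on the coefficients. Indeed, by Weyl's integration formula, $\nu_\ell$ is the density of the polynomial of a random element of $GSp_{2m}(\ZZ_\ell)$ with multiplier $p$. The Weyl discriminant contributes $\cD_\ell^2$, and passing from eigenvalues to coefficients contributes $\cD_\ell^{-1}$.

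\item[(L4)] Call an irreducible regular $\beta$ \emph{split} if $D$ is a square in $\QQ_\ell[x]/\beta$. If $\beta$ is split and prime to $f$, then $\nu_\ell(\beta f)=\nu_\ell(\beta)\nu_\ell(f)$. This is parabolic descent (cf.\ \cite{Kot05}) to the Levi subgroup $GL_{\deg\beta}\times GSp_{2m}$, applied to $\beta f$ and to $\beta$. At $\ell=p$ the test function is that of a minuscule coweight $\mu$. Our normalization multiplies it by $p^{-\langle\rho,\mu\rangle}$, so its Satake transform is $\sum_{\mu'\in W\mu}e^{\mu'}$, which factors over the two blocks.
\end{itemize}

\subsection{The mass formula}
For $f\in\cW_g$ put $\fS(f)=\prod_\ell\nu_\ell(f)$, with the primes in increasing order. Put
$$W(f)=\cD_\infty(f)\prod_{x_i\text{ not edge}}\ \prod_{j\le n_i}\frac{(j-1)!}{(2\pi)^j}\prod_{x_i\text{ edge}}\ \prod_{j\le n_i}\frac{(2j-1)!}{(2\pi)^{2j}}.$$
The inner products are the inverse volumes of the compact forms of $GL_{n_i}$ and $Sp_{2n_i}$ \cite{Gross}.

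For irreducible $f\ne D$, let $K_f=\QQ[x]/f$ and $E_f=K_f(\sqrt D)$. Let $\chi_f$ be the quadratic character of the CM extension $E_f/K_f$.

\begin{prop}\label{mass}
If $f\in\cW_g$ has $r$ distinct irreducible factors, then the ppavs belonging to $f$ satisfy
$$\sum\frac1{\#\Aut(A,\lambda)}\le2^rW(f)\fS(f).$$
If $f\ne D$ is irreducible and $|\Res(f,D)|$ is not a square, then the sum equals $W(f)\fS(f)$.
\end{prop}

\begin{proof}
This follows \cite[\S12]{Kot90}; compare \cite{AAGG,MY}. Fix a polarized abelian variety belonging to $f$, up to quasi-isogenies which preserve the polarization exactly, and let $\mathbf G/\QQ$ be its automorphism group. Frobenius acts linearly on the Dieudonn\'e module because the base field is prime. So by Tate's theorem $\mathbf G_{\QQ_\ell}$ is the centralizer of $F$ for every $\ell$, and the ppavs in this class are the $\mathbf G(\QQ)$-orbits of adelic self-dual $F$-stable lattices. Their mass is
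\begin{equation}\label{oneclass}
\tau(\mathbf G)\,W(f)\prod_\ell\Big(\cD_\ell(f)\sum_{M}\frac1{\vol\Aut(M,F)}\Big),
\end{equation}
where $M$ runs over the classes of lattices in the given $\ell$-adic space. The Tamagawa number $\tau(\mathbf G)$ has a factor $2$ for each unitary factor and $1$ for the symplectic one. By the Hasse principle for hermitian forms, the $\ell$-adic spaces determine the class. Summing over classes gives the inequality.

Now let $f\ne D$ be irreducible. The isogeny class exists and has endomorphism algebra $E_f$ \cite[Theorem 6.1]{Wa}. Its classes of polarizations form a torsor under the totally positive elements of $K_f$ modulo norms. By class field theory they realize exactly those collections of $\ell$-adic spaces which satisfy one parity condition.

Choose $\ell$ dividing $\Res(f,D)$ to odd order, and $u\in\ZZ_\ell^\times$ with Hilbert symbol $(u,\Res(f,D))_\ell=-1$. Scaling the form at $\ell$ by $u$ preserves self-dual lattices and reverses the parity. So the realized collections account for half of $\fS(f)$, which cancels $\tau(\mathbf G)=2$.
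\end{proof}

\section{Bounding the local densities}

Fix $\ell$ and $\m$, and drop the subscript $\ell$. Let $\mu(f)$ be the largest $j$ with $f\in\m^j$. This function is additive, and $\mu(f)\le\deg f$ for monic $f$.

\begin{thm}\label{local}
Let $f$ be $\m$-primary, and suppose that its edge roots all have the same multiplicity $n$, with $n=0$ if there are none.
\begin{itemize}
\item[(a)] $\nu(f)\le16^n\exp(C\deg f/\ell)$.
\item[(b)] If $f$ is regular, then $1-N\m^{-1}\le\nu(f)\le C_\ell^{\,\mu(f)}$, where $C_\ell$ depends only on $\ell$.
\end{itemize}
\end{thm}

\subsection{Flat types}
To handle edge roots we must pass through some non-semisimple classes. A \emph{type} is a polynomial $f$ as in Theorem \ref{local}, which we may declare to be \emph{flat} if $n>0$.

For a flat type we require that $x$ act semisimply and that, on the generalized eigenspace of each eigenvalue $\lambda=\pm\sqrt p$ of $F$,
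$$Fu=\lambda u+c[u,w]w\qquad\text{with }c\ne0,\ w\ne0.$$
The corresponding factor of $G$ is $\{\pm1\}\times J$, where $J$ is the stabilizer of $w$ in $Sp_{2n}$. Let $\omega_w$ be the volume form on $J$ obtained by dividing that of $Sp_{2n}$ by the symplectic volume form on the orbit of $w$. We use the measure $|c|^{-n}|\omega_w|$, which is unchanged when $w$ is rescaled. In $\cD(f)$ we replace the exponent of $|p|$ by $n(n-1)/4$.

With these conventions, define $\nu(f)$ as before. Fact (L4) still holds, since descent only uses that $1-\mathrm{Ad}\,F$ is invertible on the unipotent radical.

For any type $f$, let $h=\prod_{i\in I}(x-x_i)$. Here $I$ indexes the distinct roots of $f$, omitting the edge roots unless $f$ is flat. Put $f^\circ=f/h$, and declare $f^\circ$ flat exactly when $n>0$ and $f$ is not flat.

\subsection{Perturbing Frobenius by a transvection}
For regular $\beta$, let $T_\beta$ be the torus $t\bar t=1$ in $(\cR/\beta)\otimes\QQ_\ell$. Define a measure on the $\m$-primary polynomials of all degrees by
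$$d\sigma(\beta)=\vol\{t\in T_\beta:\ t\,h(x)\text{ is integral}\}\ \frac{d\beta}{\cD(\beta)}.$$
The polynomial $\beta=1$ has mass $1$.

\begin{prop}\label{step}
Every type satisfies
\begin{equation}\label{stepgeneral}
\nu(f)\le4\int_{\deg\beta\le\deg h}\nu(f^\circ\beta)\,d\sigma(\beta),
\end{equation}
and the $4$ can be omitted if $n=0$. If $f$ is regular, then
\begin{equation}\label{stepregular}
1-N\m^{-1}\le\nu(f)\le7\int_{\deg\beta\le\deg f,\ \mu(\beta)\le\mu(f)}\nu(\beta)\,d\sigma(\beta).
\end{equation}
\end{prop}

\begin{proof}
We count triples $(M,F,v)$ with $v\in M$ in two ways. Identities between volume forms are checked over $\overline\QQ_\ell$, and null sets of $v$ are ignored.

Let $v_i$ be the component of $v$ on which $x$ acts by $x_i$, and put $a_i=[Fv_i,v_i]$. Define
$$F'u=F(u+[u,v]v),\qquad\alpha(x)=h(x)\Big(1-\sum_{i\in I}\frac{a_i}{x-x_i}\Big).$$
Then $F'$ is again a similitude of $M$ with multiplier $p$. Since
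$$\frac{\det(T-F')}{\det(T-F)}=1-[(T-F)^{-1}Fv,v]=1-\sum_i\frac{a_i}{T+p/T-x_i},$$
its polynomial is $f^\circ\alpha$. We may assume that $\alpha$ is regular and prime to $f$.

\medskip\noindent\emph{Step 1: the class of $F'$.} For $i\in I$, the vectors $v_i,Fv_i$ span a nondegenerate plane. On its orthogonal complement in the $x_i$-eigenspace, $F'$ equals $F$ and is semisimple.

Now let $x_0=2\lambda$ be an edge root of a type which is not flat. Let $V_\lambda$ be the $\lambda$-eigenspace of $F$, and let $w$ be the component of $v$ in it. The generalized $\lambda$-eigenspace $V'_\lambda$ of $F'$ consists of the vectors
$$u'=u-\frac{h(x_0)}{\alpha(x_0)}[u,w]\,(F-\lambda)^{-1}F(v-w),\qquad u\in V_\lambda.$$
Indeed, substitution gives
\begin{equation}\label{edge}
[u',v]=\frac{h(x_0)}{\alpha(x_0)}[u',w],\qquad F'u'=\lambda u'+c[u',w]w,\qquad c=\lambda\frac{h(x_0)}{\alpha(x_0)}.
\end{equation}
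So $F'$ is flat. The spaces $V_\lambda$ and $V'_\lambda$ share the hyperplane $w^\perp$. The stabilizers of $w$ in the two are identified, compatibly with $\omega_w$, since both are built from $Sp(w^\perp/w)$, the group $w^\perp/w$ and the transvections along $w$.

In all cases $v=v_\alpha+v_0$, where $v_\alpha$ is killed by $\alpha(F'+\bar F')$ and $v_0$ is a combination of the vectors $w$. By \eqref{edge}, $F'$ and $\alpha$ determine $v_0$ up to at most two signs.

\medskip\noindent\emph{Step 2: integrating over $v$.} Let $dv$ give $M$ volume $1$, and let $G_v$ be the stabilizer of $v$, with the form $\omega_w$ on each factor $J$. Then
\begin{equation}\label{spheres}
dv=\varepsilon\prod_{i\in I}|a_i|^{n_i-1}\prod_{x_i\text{ not edge}}|D(x_i)|^{-n_i/2}\ da\ \frac{dG}{dG_v},
\end{equation}
where $\varepsilon$ has a factor $|2|^{-1}$ for each flat edge root.

To see this at a non-edge root, write $a_i=\sqrt{D(x_i)}\,s$, where $s$ is the pairing of the two $F$-eigencomponents of $v_i$. By homogeneity, $dv_i=|s|^{n_i-1}ds\,d(GL_{n_i}/GL_{n_i-1})$. At a flat edge root $a_i=-cs^2$ with $s=[v,w]$, and likewise $dv_i=|s|^{2n-1}ds\,|\omega_w|/d(Sp_{2n-2})$. At any other edge root the formula is the definition of $\omega_w$.

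We have $a_i=-\alpha(x_i)/h'(x_i)$, so $da=|\disc h|^{-1/2}d\alpha$. Also
$$\frac{\cD(f)}{\cD(f^\circ)}=|\disc h|^{1/2}\prod_{i\in I}|h'(x_i)|^{n_i-1}\prod_{x_i\text{ not edge}}|D(x_i)|^{n_i/2}\prod_{i\notin I}|\sqrt p\,h(x_i)|^{n}.$$
Inserting $1=\int_Mdv$ in the definition of $\nu(f)$ therefore gives
\begin{equation}\label{unfold}
\nu(f)=\varepsilon\,\cD(f^\circ)\int|\Res(\alpha,f^\circ)|\,m(\alpha)\,d\alpha.
\end{equation}
Here $m(\alpha)$ is the sum of $1/\vol\Aut(M,F,v)$ over the triples which give rise to $\alpha$. In this volume each factor $J$ now carries the measure $|c|^{-n}|\omega_w|$ belonging to $F'$.

\medskip\noindent\emph{Step 3: counting from the side of $F'$.} The triples $(M,F,v)$ and $(M,F',v)$ determine each other and have the same automorphisms. Let $\cR$ now act through $F'$. Reversing the roles of $F$ and $F'$ shows that the invariant $a$ of $(F',v)$ at a root $\theta$ of $\alpha$ is $h(\theta)/\alpha'(\theta)$. Equivalently,
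$$[\phi v_\alpha,v_\alpha]=\Tr\frac{\phi\,h(x)}{(F-\bar F)\,\alpha'(x)}\qquad\text{for }\phi\in(\cR/\alpha)\otimes\QQ_\ell.$$
The denominator generates the different of the order $\cR/\alpha$. This has two consequences.

First, $h$ is a unit away from $\m$, so there $\cR v$ is self-dual and equals $M$. We may thus discard this part of the triple, and replace $\alpha$ by $\beta=\alpha_\m$.

Second, for a given $(M,F')$ of type $f^\circ\beta$, the possible $v$ form one orbit under $T_\beta$ and the signs. If $v$ and $tv$ both lie in $M$, with $t\in T_\beta$, then $[\cR tv,v]\subset\ZZ_\ell$. As $v_0$ contributes nothing to this pairing, $t\,h(x)$ is integral. Hence
$$m(\alpha)\le\varepsilon'\,\frac{\nu(f^\circ\beta)}{\cD(f^\circ\beta)}\,\vol\{t\in T_\beta:\ t\,h(x)\text{ is integral}\},$$
where $\varepsilon'$ counts the signs. Note that $\varepsilon\varepsilon'\le4$, and that $\varepsilon\varepsilon'=1$ if $n=0$.

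Now $\cD(f^\circ\beta)=\cD(f^\circ)\cD(\beta)|\Res(\alpha,f^\circ)|$. By Hensel's lemma, $\alpha\mapsto\beta$ pushes $d\alpha$ forward to at most $d\beta$. This proves \eqref{stepgeneral}.

\medskip\noindent\emph{Step 4: regular $f$.} Here $f^\circ=1$. If $\alpha\notin\m$ then $m(\alpha)=1$, so \eqref{unfold} gives the lower bound.

The map $v\mapsto\alpha$ is a polynomial of degree at most $2$, with value $f$ at $v=0$. So $f$ is a signed sum of its values at the seven nonempty subset sums of any three vectors. Taking these vectors at random shows that $\alpha\notin\m^{\mu(f)+1}$ on at least $1/7$ of $M$. Integrating only over these $v$ gives the upper bound.
\end{proof}

\subsection{The total mass of $\sigma$}
Put $z=2^{1/4}$. If $\beta=\beta_1\cdots\beta_r$ is the factorization into irreducibles, then $d\sigma(\beta)=\prod d\sigma(\beta_i)/r!$, because the resultants in $d\beta$ and in $\cD(\beta)$ cancel. So it suffices to integrate over irreducible $\beta$.

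\begin{lem}\label{sigma}
There is an absolute constant $C_0$ such that, for $h\ne1$,
$$\int_{\beta\ \mathrm{irreducible}}z^{\deg\beta}d\sigma\le\frac{C_0\mu(h)}{\ell},\qquad\int_{\beta\ \mathrm{irreducible,\ not\ split}}z^{\deg\beta}d\sigma\le\frac{C_0}{\ell}.$$
\end{lem}

\begin{proof}
Parametrize $\beta$ by a root $\theta$ in a field $K/\QQ_\ell$. Let $K$ have discriminant $d_K$, ramification index $e$, residue field of size $q=\ell^{r}$, valuation $v$ and uniformizer $\varpi$. Then
$$d\beta=|d_K\disc\beta|^{1/2}\,\frac{d\theta}{\#\Aut K},$$
where $\theta$ runs over at most $r$ residue classes of $O_K$.

Let $E=K[F]/(F^2-\theta F+p)$ and $\iota(\theta)=[O_E:O_K[F]]$. The maximal compact subgroup of $T_\beta$ has volume at most $2|d_K\,Nd_{E/K}|^{1/2}$. It is all of $T_\beta$ unless $\beta$ is split. In the split case the integrality condition allows $1+2v(h(\theta))$ of its cosets. Thus
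\begin{equation}\label{dsigma}
d\sigma\le\frac{2|d_K|}{\#\Aut K}\,\iota(\theta)\,\big(1+2v(h(\theta))\big)\,d\theta,
\end{equation}
and the last factor can be dropped when $\beta$ is not split. By Serre's mass formula \cite{Se78}, the sum of $|d_K|/\#\Aut K$ over the fields with given $e$ and $r$ is $q^{1-e}/r$.

We claim that $v(h(\theta))$ has mean $O(je\mu(h))$ on any disc of radius $q^{-j}$ in our residue classes. Let $\theta_0$ be the unramified root in that class of a lift of $P$. Some coefficient of $h(\theta_0+\varpi X)$ has valuation at most $e\mu(h)$, while the coefficient of $X^i$ has valuation at least $i$. So the content has valuation at most $e\mu(h)$, and there are at most $e\mu(h)$ integral roots. Each root contributes $O(j)$ to the mean, which proves the claim.

It remains to bound the sets $S_j=\{\iota\ge q^j\}$ for $j\ge1$. We have $\theta\in S_j$ exactly when $(F-b)/\varpi^j$ is integral for some $b\in O_K$, that is, when
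$$\theta\equiv2b\pmod{\varpi^j},\qquad b^2-\theta b+p\equiv0\pmod{\varpi^{2j}}.$$

Suppose $\ell\ne p$. Then $b^2\equiv p$ mod $\varpi^j$, which leaves at most $2q^{\lfloor j/2\rfloor}$ classes $b$ mod $\varpi^j$. Each determines $\theta$ mod $\varpi^{2j}$. So $\sum_jjq^j\vol(S_j)\ll1/q$, and the first integral is $\ll\mu(h)\sum_{e,r}e(z/\ell)^{er}\ll\mu(h)/\ell$.

Suppose $\ell=p$. If $e=1$, then $F^2-\theta F+p$ is Eisenstein or separable mod $\varpi$, so $S_j$ is empty. In general $S_j$ lies in $\{v(\theta^2-4p)\ge2j\}$, a union of discs of radius $q^{-2j}$. This set has volume at most $2q^{-j}$, and at most $2q^{3e-2j}$ when $2j>3e$. So $\sum_jjq^j\vol(S_j)\ll e^2$. The additional contribution is $\ll\mu(h)\sum_{e\ge2,\,r}e^3(z^2/\ell)^{(e-1)r}\ll\mu(h)/\ell$.

Dropping the last factor of \eqref{dsigma} gives the second estimate in the same way.
\end{proof}

\subsection{Proof of Theorem \ref{local}}
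Let $s(f)$ be the number of steps $f\mapsto f^\circ\beta$ needed to reach a regular polynomial. Then $s(f)\le2\deg f$, and at most $2n$ of these steps involve edge roots.

\subsubsection{Part (a) for large $\ell$}
Suppose $a=e^{C_0/\ell}\le z$. Lemma \ref{sigma} gives $\int a^{\deg\beta}d\sigma\le a^{\deg h}$. Let $R$ be the supremum of $\nu(f)a^{-\deg f}$ over regular $f$ of degree at most $m$; it is finite by (L3). For such an $f$ of degree $k$, \eqref{stepgeneral} gives $\nu(f)\le1+R(a^k-1)$. If $R>1$ this yields $R\le R-(R-1)a^{-m}$, which is absurd. So $\nu(f)\le a^{\deg f}$ for regular $f$. Induction on $s(f)$ now gives $\nu(f)\le16^na^{\deg f}$ in general.

\subsubsection{Part (b)}
Fix $\ell$. Let $S(\mu)$ be the supremum of $\nu(f)$ over all $p$, all $\m$ and all regular $\m$-primary $f$ with $\mu(f)\le\mu$. By \eqref{stepregular},
$$\nu(f)\le7e^{C_0\mu}\sup_\beta z^{-\deg\beta}\nu(\beta),$$
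over $\beta$ with $\deg\beta\le\deg f$ and $\mu(\beta)\le\mu$. Once $\deg\beta$ is large in terms of $\mu$, the coefficient of $\nu(\beta)$ is below $1/2$. With (L3) this shows that $S(\mu)$ is finite.

Choose $\mu_0$ so that $z^{-\mu}e^{C_0}(1+C_0\mu z^{\mu/2})\le1/28$ for $\mu>\mu_0$. Choose $b\ge\max\{14,S(\mu_0)\}$ with $e^{C_0/b}\le z^{1/2}$. We prove by induction that $S(\mu)\le b^{2\mu-1}$ for $\mu\ge1$. We may take $\mu>\mu_0$. Put $R=\max\{1,S(\mu)b^{1-2\mu}\}$.

In \eqref{stepregular}, write $\beta\ne1$ as $\beta_0\beta_1\cdots\beta_r$, where $\beta_1,\dots,\beta_r$ are its split irreducible factors. At most one $\beta_i$ has $\mu(\beta_i)=\mu$. By (L4) and induction,
$$\nu(\beta)\le R\,b^{2\mu(\beta)-\max(r,1)}\le R\,b^{2\mu-\max(r,1)}z^{\deg\beta-\mu}.$$
Integrating with Lemma \ref{sigma} gives
$$\nu(f)\le7+7R\,b^{2\mu-1}z^{-\mu}e^{C_0}\big(1+C_0\mu e^{C_0\mu/b}\big)\le\Big(\frac12+\frac R4\Big)b^{2\mu-1}.$$
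Hence $R=1$.

\subsubsection{Part (a) for the remaining $\ell$}
There are finitely many such $\ell$, so it suffices to prove $\nu(f)\le B^{\deg f+s(f)}$ for a large constant $B\ge b^2$. For regular $f$ this follows from (b). Otherwise put $k=\deg h$ and factor $\beta$ as above. By (L4), part (b) and induction on $s(f)$,
$$\nu(f^\circ\beta)\le B^{\deg f+s(f)-1}\,z^{\deg\beta-k}\,(b^2/B)^r.$$
The last two factors have integral at most $z^{-k}\exp(C_0+C_0kb^2/B)$, which is at most $e^{C_0}$ for large $B$. Taking $B\ge4e^{C_0}$ closes the induction. \qed

\section{Bounding the contribution of each factorization type}

\subsection{The product of the local densities}
Write $f\in\cW_g$ as $D^n\prod f_i^{n_i}$, with distinct irreducible $f_i\ne D$ of degrees $m_i$.

The function $L(s,\chi_{f_i})$ has conductor $p^{O(m_i^2)}$. By the Hadamard product, the completed $L$-function increases for real $s\ge1$. So, as in \cite{Li},
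\begin{equation}\label{shift}
L(1,\chi_{f_i})\le p^{O(\delta m_i^2)}L(1+\delta,\chi_{f_i})\qquad(0<\delta\le1).
\end{equation}
Taking $\delta=1/(g\log p)$ gives $L(1,\chi_{f_i})\le(Cg\log p)^{m_i}$.

Call $\ell$ \emph{bad} if it divides $\disc(D\prod f_i)$. This integer has size $e^{O(\Lambda)}$, so there are $O(\Lambda)$ bad primes, and the sum of their reciprocals is $O(\log\log\Lambda)$. Use (L2) where it applies and Theorem \ref{local}(a) elsewhere. This gives
\begin{equation}\label{series}
\fS(f)\le e^{O(g\log\log\Lambda)}\,256^{n\omega}\prod_iL(1,\chi_{f_i}),
\end{equation}
where $\omega$ is the number of primes dividing $2p\Res(D,f/D^n)$. That integer is at most $2p(4p)^{g-2n}$ in absolute value, so for every $\delta>0$
\begin{equation}\label{omega}
\omega\le\delta(g-2n)\log4p+O_\delta(1).
\end{equation}

\subsection{Summing over Weil polynomials}

\begin{defn}
The \emph{blocks} of $f$ are $D^n$ and the $f_i^{n_i}$. A block $f_i^{n_i}$ is \emph{simple} if $n_i=1$. The \emph{power blocks} are $D^n$ and those with $m_i=1$. The \emph{head} of $f$ is a simple or power block of the largest degree. The \emph{defect} $j$ is $g$ minus that degree, with $j=g$ if there is no head.
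\end{defn}

Put $Y=\max\{\sqrt p,\kappa g\}$ and $\mathcal M=(Y\sqrt p)^{g^2/2}$. Note that $\log gp\asymp\log Y$.

\begin{prop}\label{upper}
The number of ppavs of defect $j$ is at most $\mathcal M\,Y^{O(g)-gj/10}$. If $j$ is bounded, then at most $p^{g^2/2}Y^{O(g)}$ of them have a simple head, and at most $(\kappa g\sqrt p)^{g^2/2}Y^{O(g)}$ have a power block as head.
\end{prop}

\begin{proof}
Write the roots of $f$ as $\sqrt p\,u$ with $|u|\le2$. This extracts a factor $p^{d/2}$ from $W(f)$. We estimate what remains.

By Stirling's formula, a non-edge root of multiplicity $k$ contributes at most
\begin{equation}\label{stirling}
4^{k(k+1)/4}\prod_{i\le k}\frac{(i-1)!}{(2\pi)^i}=(\kappa k)^{k^2/2}e^{O(k\log2k)}.
\end{equation}
The two edge roots, together with their difference, contribute
$$4^{n^2}\prod_{i\le n}\Big(\frac{(2i-1)!}{(2\pi)^{2i}}\Big)^2=(2\kappa n)^{2n^2}e^{O(n\log2n)}.$$
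Differences of roots which are not both in the head contribute at most $4^{gj}$. Differences within a simple head contribute at most $(4g)^{g/2}$. For this, write the Vandermonde determinant in the basis of monic Chebyshev polynomials and apply Hadamard's inequality.

There are at most $C^g$ choices of $n$ and the pairs $(m_i,n_i)$. For each choice, \eqref{count} bounds the number of $f$. By Minkowski's bound \cite{Se07}, $\#\Aut(A,\lambda)\le g^{O(g)}$. Since $n(g-2n)\le gj$, the estimates \eqref{series} and \eqref{omega} give $\fS(f)\le Y^{O(g)}(Cp^{1/100})^{gj}$. By Proposition \ref{mass}, each choice accounts for at most
\begin{equation}\label{pattern}
Y^{O(g)}\,(Cp^{1/100})^{gj}\,p^{g^2/4}\,(\sqrt p)^{Q_1/2}(\kappa g)^{Q_2/2}
\end{equation}
ppavs, where
$$Q_1=\sum m_i^2,\qquad Q_2=4n^2+\sum m_i(n_i^2-1).$$

A simple or power block of degree $b$ adds exactly $b^2$ to $Q_1+Q_2$. Any other block has $m_i,n_i\ge2$ and adds at most $\frac34b^2$. So
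$$Q_1+Q_2\le g\max\{g-j,\tfrac34g\}\le g^2-gj/4.$$
As $Y$ is large, $Cp^{1/100}Y^{-1/8}\le Y^{-1/10}$, and the first claim follows. For the others, use \eqref{pattern} with $Q_2\le j^2$ when the head is simple, and with $Q_1\le1+j^2$ when it is a power block.
\end{proof}

\subsection{Powers of a supersingular curve}
The following is the construction of \cite{LT}, made uniform in $p$.

\begin{prop}\label{lower}
$N(x^g)\ge(\kappa g\sqrt p)^{g^2/2}\,Y^{-O(g)}$.
\end{prop}

\begin{proof}
There is an elliptic curve over $\FF_p$ with Frobenius $\sqrt{-p}$ and endomorphism ring $\ZZ[\sqrt{-p}]$ \cite[Theorem 6.1]{Wa}. Give its $k$th power the product polarization. The $\ell$-adic lattice $M_k$ is then $\ZZ_\ell[\sqrt{-p}]^k$, and $[Fv,v]$ is a unit for each basis vector $v$.

Put $\nu_k=\cD_\ell(x^k)/\vol\Aut(M_k,F)$, and let $v$ be the last basis vector. By \eqref{spheres}, the orbits of the unit multiples of $v$ have total volume at least $\vol(\ZZ_\ell^{\times2})\,\nu_{k-1}/\nu_k$. This volume is at most $1$, so $\nu_g\ge8^{-g}$.

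Use this bound for $\ell\mid2p$. By (L2) and the class number formula, the other primes contribute $\gg p^{-1/2}$. So \eqref{oneclass} gives $N(x^g)\gg64^{-g}p^{-1/2}W(x^g)$. Finally, $W(x^g)$ is $p^{d/2}$ times \eqref{stirling} with $k=g$.
\end{proof}

\section{Counting simple abelian varieties}

In this section $g\to\infty$ and $p\ge g^{3/2}$. All estimates are uniform in such $p$.

\begin{thm}\label{simple}
Summing over irreducible $f\in\cW_g$, we have
$$\sum N(f)=(2+o(1))p^d\qquad\text{and}\qquad\sum W(f)L(1,\chi_f)\le p^{d+o(g)}.$$
Non-ordinary varieties contribute $o(p^d)$ to the first sum.
\end{thm}

We will show that $\sum W(f)\sim p^d$, and then that $\fS(f)$ has mean $1+o(1)$ with respect to the weights $W(f)$.

\subsection{The archimedean factor}
For a monic real $f$ of degree $g$ with roots $\sqrt p\,u_1,\dots,\sqrt p\,u_g$, where $u_i\in[-2,2]$, put
$$\Phi(f)=\prod_{i<j}|u_i-u_j|\prod_i(4-u_i^2)^{1/2},\qquad w(f)=(2\pi)^{-g}p^{d/2}\Phi(f).$$
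Put $\Phi=w=0$ for other $f$. Then $w=W$ on regular $f\in\cW_g$. Weyl's integration formula for $USp(2g)$ says that $\int w\,dc_1\cdots dc_g=p^d$.

For any monic polynomials $P_j$ of degree $j$,
\begin{equation}\label{vandermonde}
\Phi=\big|\det\big(P_j(u_i)(4-u_i^2)^{1/2}\big)_{1\le i\le g,\ 0\le j<g}\big|.
\end{equation}
With Chebyshev polynomials of the second kind, this gives $\Phi\le(4g)^{g/2}$.

Let $\bP$ be the probability measure on integer polynomials proportional to $w$. Put $H=\lfloor p^{g/100}\rfloor$. Let $\bQ$ be the law of $f_*+\Delta$, where $f_*$ has law $\bP$ and $\Delta$ is an independent uniform integer polynomial of degree at most $3g/4$ with coefficients in $[0,H)$.

\begin{prop}\label{arch}
We have $\sum_{f\in\cW_g}w(f)=(1+o(1))p^d$. The total variation distance between $\bP$ and $\bQ$ is at most $p^{-cg}$.
\end{prop}

\begin{proof}
Let $\Omega(\eta)=\{\Phi\ge\eta g^{g/2}\}$, for $0<\eta\le1$.

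\medskip\noindent\emph{Step 1: small values of $\Phi$.} Let $\zeta,\zeta'$ run over the $2g$ points $e^{\pm i\theta_j}$, and put $r=1-1/2g$. Then
$$\Phi^4\le4^g\prod_{\zeta\ne\zeta'}|\zeta-\zeta'|,\qquad\sum_{\zeta,\zeta'}\log|1-r\zeta/\zeta'|=-\sum_{k\ge1}\frac{r^kt_k^2}k.$$
Since $\sqrt r\,|\zeta-\zeta'|\le|1-r\zeta/\zeta'|$, we get
\begin{equation}\label{energy}
\Phi\le C^gg^{g/2}\exp\Big(-c\sum_{k\le g}t_k^2/k\Big).
\end{equation}
Sum over $c_g,\dots,c_1$ in turn, using \eqref{newton}. This gives $\sum\Phi^{1/2}\le C^gg^{g/4}p^{d/2}/\sqrt{g!}$. Hence
\begin{equation}\label{tail}
\sum_{f\notin\Omega(\eta)}w(f)\le C^g\eta^{1/2}p^d,
\end{equation}
and the same holds for the integral.

\medskip\noindent\emph{Step 2: small perturbations.} Let $f\in\Omega(\eta)$ and $\tilde f(u)=\prod(u-u_i)$. Applying the bound $(4g)^{g/2}$ to all roots but one gives $|\tilde f'(u_i)|(4-u_i^2)^{1/2}\ge2^{-g}\eta$. So the numbers $|\tilde f'(u_i)|$, $|u_i-u_j|$ and $4-u_i^2$ are all at least $\delta=C^{-g}\eta^2$.

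Add to $\tilde f$ a polynomial of lower degree which is bounded by $\varepsilon\le\delta^2/g^3$ on $[-2,2]$. The sum changes sign within $O(\varepsilon/\delta)$ of each $u_i$. So its roots still lie in $[-2,2]$, and $\Phi$ is multiplied by $1+O(C^g\varepsilon\eta^{-4})$.

\medskip\noindent\emph{Step 3: replacing sums by integrals.} Fix $C_1$ so that \eqref{tail} is $o(p^d)$ for $\eta\asymp C_1^{-g}$, and consider only such $\eta$. Let $S_k(\eta)$ be obtained from $w1_{\Omega(\eta)}$ by summing over $c_1,\dots,c_k$ and integrating over the other coefficients.

Changing each $c_k$ with $k>g/2$ by at most $1$ gives $\varepsilon\le C^gp^{-g/4}$. By Step 2, $S_g$ and $S_{\lfloor g/2\rfloor}$ therefore bound each other, up to factors $1+o(1)$ in their values and in $\eta$.

For $k\le g/2$ we compare $S_k$ with $S_{k-1}$ by moving the roots along a vector field, a device familiar from \cite{Jo}. Let
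$$\xi=\sum_iq(u_i)\,\partial/\partial u_i,\qquad q(u)=(4-u^2)R(u),$$
where $R$ has degree less than $k$ and is determined by $\sum_iq(u_i)u_i^{j-1}=\delta_{jk}$ for $1\le j\le k$. Then $\xi$ fixes $c_1,\dots,c_{k-1}$ and moves $c_k$ at speed $p^{k/2}$.

On $\Omega(\eta)$, the Gram matrix of this linear system has least eigenvalue at least $C^{-k}$. Indeed, suppose that a polynomial of degree less than $k$, with coefficient vector of length $1$, is at most $\lambda(4-u_i^2)^{-1/2}$ at each $u_i$. Let $R_0$ be its monic factor containing the roots of modulus at most $3$. Then $R_0$ satisfies the same bound with $C^k\lambda$ in place of $\lambda$. In \eqref{vandermonde}, take $P_j$ to be a monic Chebyshev polynomial for $j<\deg R_0$, and $R_0$ times one for the other $j$. If $C^k\lambda\le1$, this gives $\Phi\le(16g)^{g/2}(C^k\lambda)^{g/2}$. The claim follows.

Let $L_k$ bound $|\xi\log\Phi|$ and the divergence of $\xi$ on $\Omega(\eta)$. The divergence is taken with respect to $w\,dc$, which is proportional to $\prod_{i<j}(u_i-u_j)^2\prod(4-u_i^2)^{1/2}du$. It equals
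$$\sum_{i,j}\frac{q(u_i)-q(u_j)}{u_i-u_j}-\sum_iu_iR(u_i)+\sum_i(\partial_iq)(u_i),$$
where $\partial_i$ differentiates the coefficients of $q$ with respect to $u_i$. There is a similar formula for $\xi\log\Phi$. Thus $L_k\le C^kg^C$.

For bounded $k$ we need more. By \eqref{energy}, each fixed power sum of the $u_i$ is $g$ times the moment of the arcsine law, up to $O(\sqrt g)$. So the coefficients of $q$ are $O(1/g)$, and those of $\partial_iq$ are $O(1/g^2)$. The main term of the double sum vanishes, since the arcsine law has zero Hilbert transform on $(-2,2)$. Hence $L_k=O_k(\sqrt g)$.

It follows that $\varepsilon_k=L_kp^{-k/2}$ satisfies $\sum\varepsilon_k=o(1)$. Flowing for times up to $p^{-k/2}$ gives $S_k(\eta)\le e^{\varepsilon_k}S_{k-1}(e^{-\varepsilon_k}\eta)$, and the same with $k$ and $k-1$ exchanged. With \eqref{tail}, this proves the first claim.

\medskip\noindent\emph{Step 4.} Take $\eta=p^{-g/100}$. Adding $\Delta$ gives $\varepsilon\le C^gHp^{-g/8}$, so on $\Omega(\eta)$ it multiplies $w$ by $1+O(p^{-cg})$. With \eqref{tail}, this proves the second claim.
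\end{proof}

Call an event \emph{rare} if its probability is $O(p^{-cg})$. It does not matter whether we use $\bP$ or $\bQ$.

By \emph{the model} we mean the variant of $\bQ$ in which $f_*$ is fixed and the coefficients of $\Delta$ are Haar-random in $\widehat\ZZ$. In the model, different primes are independent. Given $f_*$, probabilities modulo any integer up to $H^{1/2}$ agree with the model up to a factor $1+O(H^{-1/3})$.

For an ideal $\mathfrak a\subset\ZZ[x]$ of finite index, the model satisfies
\begin{equation}\label{ideal}
\mathrm{Prob}(f\in\mathfrak a)\le(N\mathfrak a)^{-3/4}.
\end{equation}
To see this, let $b_i$ generate the leading coefficients of the elements of degree $i$ in $\mathfrak a$. The $b_i$ are non-increasing. If $f\in\mathfrak a$ is possible, then $N\mathfrak a=\prod_{i<g}b_i$, while $\Delta$ is uniform on a subgroup of order $\prod_{i\le3g/4}b_i$.

\subsection{Rare events can be discarded}
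Let $r_f(\ell)$ be the number of roots of $f$ in $\FF_\ell$. Call $f$ \emph{sparse} if
$$\sum_{\ell\le H}r_f(\ell)/\ell\le g(\log p)^{3/4}.$$

\begin{lem}
If $\log p>\log^2g$, every $f$ is sparse. Otherwise $f$ is sparse outside a set of $\bP$-measure at most $\exp(-g\log^3g)$.
\end{lem}

\begin{proof}
The first claim follows from $r_f(\ell)\le g$. For the second, put $k=\lfloor\log^4g\rfloor$ and $R=\lfloor g/\log g\rfloor$. Let $\Sigma$ be the set of primes $2k<\ell\le H^{1/k}$ with $r_f(\ell)\ge R$. If $\sum_{\ell\in\Sigma}1/\ell<1$, then Mertens' theorem gives $\sum_{\ell\le H}r_f(\ell)/\ell\ll g\log\log g$, and $f$ is sparse.

Otherwise the sum of $1/(\ell_1\cdots\ell_k)$ over $k$-tuples of distinct primes in $\Sigma$ is at least $2^{-k}$. On $\mathcal B$, the last $\lfloor g/2\rfloor$ coefficients are equidistributed modulo $\ell_1\cdots\ell_k$, up to a factor $2$. So a given tuple lies in $\Sigma$ for at most a fraction $2/R!^k$ of $\mathcal B$. As $R!\ge e^{g/2}$, Markov's inequality shows that this case covers at most a fraction $e^{-gk/4}$ of $\mathcal B$. Finally, each $f$ has $\bP$-measure at most $g^g/\#\mathcal B$.
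\end{proof}

For sparse $f$ and fixed $\delta>0$ we have
\begin{equation}\label{sparse}
\sum_\ell r_f(\ell)\,\ell^{-1-\delta/g}=o(g\log p).
\end{equation}
Apply \eqref{shift} with $\delta/g$ in place of $\delta$, and then \eqref{series}. This shows that $L(1,\chi_f)$ and $\fS(f)$ are at most $p^{o(g)}$ for sparse irreducible $f$. For every irreducible $f$ they are at most $(g\log p)^{O(g)}$.

With the lemma, this proves the second estimate of Theorem \ref{simple}. For irreducible $f$, the automorphisms of a ppav are roots of unity in $E_f$, and there are $O(g^2)$ of them. So it also shows that \emph{any rare set of irreducible $f$ contributes $o(p^d)$ to $\sum N(f)$.}

\subsection{The Galois group}
For regular $f$, the Galois group of $T^gf(T+p/T)$ acts by signed permutations on the $g$ numbers $\sqrt{D(x_i)}$. Let $\rho_f$ be this $g$-dimensional representation. Call $f$ \emph{generic} if it is irreducible, the image of $\rho_f$ contains a single sign change, and $|\Res(f,D)|$ is not a square.

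\begin{lem}
Non-generic $f$ are rare.
\end{lem}

\begin{proof}
Consider the primes $\ell\equiv1$ mod $4$ in $(H^{1/10},2H^{1/10}]$, and two possible shapes of $f$ mod $\ell$. The first is that $f$ is irreducible. The second is $(x-a)P$ or $(x-a)(x-b)P$, with $P$ irreducible of odd degree, where $\chi=-1$ at $x-a$ and $\chi=1$ at the other factors.

Each shape has probability $\gg1/g$ in the model. This follows from Weil's Riemann hypothesis, which counts irreducible polynomials with at most $g/4$ prescribed leading coefficients and a prescribed value of a quadratic character modulo $D$. By Chebyshev's inequality, both shapes occur for some $\ell$ outside a rare event.

For the second shape, the $(\deg P)$th power of Frobenius is a single sign change. Moreover $\pm\Res(f,D)$ is a non-residue mod $\ell$.
\end{proof}

Let $f\in\cW_g$ be generic. A single sign change fixes one conjugate of $E_f$ and acts as complex conjugation on another. So the only roots of unity in $E_f$ are $\pm1$, and Proposition \ref{mass} gives
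\begin{equation}\label{exact}
N(f)=2w(f)\fS(f).
\end{equation}

The representation $\rho_f$ is irreducible, since its image is transitive and contains every sign change. At most $C^g$ generic $f$ share the same $\rho_f$. Indeed, the image contains at most $g^2$ reflections, and $E_f$ is the fixed field of the stabilizer of a $(-1)$-eigenvector of one of them. Moreover $E_f$ contains at most $2\cdot4^g$ Weil $p$-numbers, since each is determined up to sign by the divisor of $p$ which it generates.

\subsection{Large primes}
Put
$$\lambda_f(\ell)=\sum_{a\in\FF_\ell,\ f(a)=0}\chi((\ell,x-a)).$$
For regular $f$, (L2) and Theorem \ref{local} give
\begin{equation}\label{logs}
\log\nu_\ell(f)=\frac{\lambda_f(\ell)}\ell+O(e_\ell),\qquad e_\ell=\frac{s_\ell}\ell+\sum_{P\mid f\bmod\ell}\ell^{-\max(2,\deg P)}.
\end{equation}
Here $s_\ell$ is the total degree, with multiplicity, of the irreducible factors of $f$ mod $\ell$ which are repeated or divide $D$. It vanishes unless $\ell$ is bad. So $\sum_{\ell>H^{1/20}}e_\ell=o(1)$ for regular $f\in\cW_g$.

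We treat the largest primes with a large sieve in the manner of Duke and Kowalski \cite{DK}, keeping track of the degree.

\begin{lem}\label{large}
There is an absolute integer $\gamma\ge1$ such that $\sum_{\ell>H^\gamma}\lambda_f(\ell)/\ell=o(1)$ outside a rare event.
\end{lem}

\begin{proof}
Let $\mathcal F$ be a set of sparse generic $f\in\cW_g$ with distinct $\rho_f$. Extend $\lambda_f$ multiplicatively to squarefree integers, and by zero elsewhere. For $f,f'\in\mathcal F$ put
$$G_{ff'}(N)=\frac1N\sum_n\lambda_f(n)\lambda_{f'}(n)e^{-n/N}=\frac1{2\pi i}\int_{(2)}L(s,\rho_f\otimes\rho_{f'})\,U(s)\,\Gamma(s)\,N^{s-1}ds,$$
where $U$ is the correcting Euler product.

Let $\vartheta=1/\log g$ and $\Re s\ge1-\vartheta$. Every Euler factor of $U$ is at most $(1+\ell^{\vartheta-1})^{2g^2}$. For $\ell>g^{10}$, other than the $O(\Lambda)$ bad primes, it is $1+O(g^4\ell^{2\vartheta-2})$. So $|U(s)|\le\exp(O(g^2\sqrt{\log p}))$.

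The $L$-function is a product of Hecke $L$-functions, of total degree $g^2$ and conductor $e^{O(g\Lambda)}$. It is entire, except for a simple pole at $1$ when $f=f'$. On the line $\Re s=1-\vartheta$, the convexity bound \cite{Ra} is
$$e^{O(\vartheta g\Lambda)}(2+|s|)^{\vartheta g^2}\zeta(1+\vartheta)^{g^2}.$$
Move the contour to this line, and put $X=e^{C_2g\Lambda}$ with $C_2$ large. For $N\ge X$ we find that $G_{ff'}(N)$ is the residue at $1$, up to $O(e^{-\Lambda})$.

The residue does not depend on $N$, so we may estimate it at $N=X$. For any fixed $\delta>0$, \eqref{sparse} gives
$$G_{ff}(X)\ll X^{\delta/g}\prod_\ell\big(1+g\,r_f(\ell)\,\ell^{-1-\delta/g}\big)\le e^{\delta C_2\Lambda+o(\Lambda)}.$$
As $\#\mathcal F\le e^\Lambda$, the matrix $(G_{ff'}(N))$ has norm at most $e^{o(\Lambda)}$. By duality, for $N\ge X$ and $|a_n|\le1$,
\begin{equation}\label{sieve}
\sum_{f\in\mathcal F}\Big|\sum_{N<n\le2N}\frac{a_n\lambda_f(n)}n\Big|^2\le e^{o(\Lambda)}.
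\end{equation}

Let $y\ge H^\gamma$, and suppose that $S=\sum_{y<\ell\le2y}\lambda_f(\ell)/\ell$ satisfies $|S|>\Lambda^{-20}$. Put $k=\lceil\log X/\log y\rceil\ll g^2/\gamma$. For $j\ge2$, the $j$th power sum of the terms of $S$ is at most $y^{-j/3}$. By Newton's identities, their $k$th elementary symmetric function is $(1+o(1))S^k/k!$.

This symmetric function is a sum of $k$ sums as in \eqref{sieve}. So the number of such $f\in\mathcal F$ is at most $e^{o(\Lambda)}\Lambda^{50k}$. Since $\log\Lambda\ll\log p$, this is at most $e^{\Lambda/10}$ if $\gamma$ is large enough. The sparse generic $f$ are covered by $C^g$ sets $\mathcal F$, and each $f$ has $\bP$-measure at most $e^{-\Lambda/5}$. Thus, outside a rare event, $|S|\le\Lambda^{-20}$ for every $y=2^iH^\gamma$ up to and including the first one, $y_*$, which exceeds $\exp(\Lambda^{10})$.

For $t\ge y_*$, the effective Chebotarev theorem \cite{LO} for $E_f/K_f$ gives
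$$\sum_{\ell\le t}\lambda_f(\ell)\log\ell=-t^{b}/b+O\big(te^{-c\sqrt{(\log t)/g}}\big).$$
The first term is present only if $L(s,\chi_f)$ has an exceptional zero $b$. In that case the bound on $S$ at $y_*$ forces $y_*^{b-1}\ll\Lambda^{-10}$. Partial summation now shows that the primes beyond $y_*$ contribute $o(1)$.
\end{proof}

\subsection{Primes of intermediate size}
These primes can be larger than the coefficients of $\Delta$. We use a linear recurrence argument of the kind introduced by Konyagin \cite{Kon}; see also \cite{BV}.

\begin{lem}\label{medium}
Outside a rare event, $\sum_{H^{1/20}<\ell\le H^\gamma}\lambda_f(\ell)/\ell=o(1)$.
\end{lem}

\begin{proof}
Put $J=\lfloor\sqrt g\rfloor$. Call a nonzero integer polynomial \emph{small} if it has degree at most $4\gamma$ and height at most $H^{3\gamma/J}$. There are $H^{o(1)}$ of these.

Let $n\le H^{2\gamma}$ and $(t,n)=1$. Suppose that $ta^i/n$ is congruent mod $1$ to a real number $u_i$ with $|u_i|\le H^{-1/2}$, for $0\le i\le2J$. We claim that $a$ is a root mod $n$ of a small polynomial.

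Let $u$ be the linear functional $x^i\mapsto u_i$. The matrix $(u_{i+j})$ differs from an integer matrix by $1/n$ times an integer matrix of rank one. So its minors lie in $\frac1n\ZZ$, and those of size $4\gamma+1$ are too small to be nonzero. Hence there is a nonzero $P_1$ of degree at most $4\gamma$ with $u(x^iP_1)=0$ for $i\le J$.

By the pigeonhole principle, some nonzero $P_2$ of degree at most $J$ and height at most $n^{1/J}$ vanishes at $a$ mod $n$. For $i\le J$, the number $u(x^iP_2)$ is then an integer of absolute value less than $1$, so it is zero. By B\'ezout's identity, $u$ kills the primitive greatest common divisor $P_3$ of $P_1$ and $P_2$. Thus $P_3(a)\equiv0$ mod $n$. Mignotte's bound for divisors of $P_2$ shows that $P_3$ is small, which proves the claim.

For $\ell$ in our range, call $a\in\FF_\ell$ \emph{exceptional} if it is a root of a small polynomial; this includes $a=0$. An irreducible $f\in\cW_g$ has an exceptional root only when $\ell$ divides its resultant with a small polynomial. There are $H^{o(1)}$ such primes. So we may omit exceptional roots from $\lambda_f(\ell)$.

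Let $a$ be non-exceptional modulo two distinct primes $\ell,\ell'$. Detect the condition $\ell\ell'\mid f(a)$ by additive characters. By the claim, for a nontrivial character each run of $2J+1$ coefficients of $\Delta$ contributes a factor of at most $H^{-1/2}$. So the condition has $\bQ$-probability $1/\ell\ell'+O(H^{-\sqrt g/6})$.

The sum of $\chi$ over the non-exceptional $a\in\FF_\ell$ is $O(H^{o(1)})$. The diagonal terms contribute at most $\sum g^2/\ell^2$. So the modified sum has second moment at most $H^{-1/20+o(1)}$, and Chebyshev's inequality applies.
\end{proof}

\subsection{Small primes}
Let $y_0$ be a large constant and put $y_j=y_0^{2^j}$. For $y=y_j<H^{1/20}$ put
$$Z_j=y^{1/8}\Big(\Big|\sum\frac{\lambda_f(\ell)}\ell\Big|+\sum e_\ell\Big),$$
where both sums run over $y<\ell\le\min(y^2,H^{1/20})$.

\begin{lem}\label{small}
There is an event $\mathcal G$ with rare complement such that $\bE_\bQ[e^{Z_j}1_{\mathcal G}]\ll1$ for all $j$.
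\end{lem}

\begin{proof}
We first work in the model, with $|t|\le2y^{1/4}$. We have $\bE\binom{r_f(\ell)}i\le1/i!$ for $i\le3g/4$, so $\bE e^{r_f(\ell)}\ll1$. Also $\bE\lambda_f(\ell)=O(1/\ell)$ for $\ell\ne p$. Hence $\bE e^{t\lambda_f(\ell)/\ell}=1+O(\ell^{-3/2})$ for $\ell\ne p$, and the prime $p$ contributes a bounded factor.

There are $O(\ell^{s/2})$ squarefull polynomials of degree $s$. So \eqref{ideal} gives $\mathrm{Prob}(s_\ell=s)\ll\ell^{-s/4}$. Expand the exponential of the other part of $e_\ell$ as a product over $P$, and use \eqref{ideal} again. By Cauchy--Schwarz we get $\bE e^{te_\ell}=1+O(|t|\ell^{-5/4})$.

Thus each of the two sums $\Sigma$ in $Z_j$ satisfies $\bE\exp(y^{1/4}|\Sigma|)\ll1$. Likewise, the sum of the absolute values of its terms has a bounded exponential moment.

Let $k_j$ be the largest even integer with $y^{2k_j}\le H^{1/2}$. For even $k\le k_j$, each term in the expansion of $\Sigma^k$ is determined modulo an integer up to $H^{1/2}$. So
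$$\bE_\bQ\Sigma^k\ll k!\,(y^{-k/4}+H^{-1/3})\ll k!\,y^{-k/4}.$$
It follows that $\bQ(Z_j>2k)\ll y^{-k/8}$. Take $\mathcal G$ to be the event that $Z_j\le2k_j$ for all $j$. Its complement is rare because $y_j^{k_j}\ge H^{3/20}$.
\end{proof}

Put $\Pi_j=\prod_{\ell\le y_j}\nu_\ell(f)$ for regular $f$, and $\Pi_j=0$ otherwise.

\begin{lem}\label{fixed}
For fixed $j$, every moment of $\Pi_j$ under $\bQ$ is bounded, and $\bE_\bQ\Pi_j=1+o(1)$.
\end{lem}

\begin{proof}
Call $\m=(\ell,P)$ \emph{singular} if, modulo $\ell$, the factor $P$ of $f$ is repeated or divides $D$. By (L2) and Theorem \ref{local}(b), for $\ell\le y_j$ we have $|\log\nu_\ell(f_\m)|\ll_j\mu(f_\m)$ at singular $\m$, and $|\log\nu_\ell(f_\m)|\ll1/N\m$ at the others.

Suppose $D\notin\m$. If $\m$ is singular with $\mu(f_\m)=\mu$, then $f$ lies in $(\ell,P^2)\cap\m^\mu$, which has index at least $N\m^{\max(2,\mu(\mu+1)/2)}$. These conditions depend only on $f$ modulo $\prod_{\ell\le y_j}\ell^{g+1}$, which is below $H^{1/2}$. Expanding the product over $\m$ and using \eqref{ideal}, we bound the $k$th moment by
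$$O_{j,k}(1)\prod_\m\big(1+O_{j,k}(N\m^{-3/2})\big),$$
which converges. In the same way, the ideals with $N\m>R$ contribute $O_j(R^{-1/2})$ to the mean of $\sum_\m|\log\nu_\ell(f_\m)|$. Both estimates also hold when all coefficients of $f$ are Haar-random.

For each of the remaining $\m$, the factor $\nu_\ell(f_\m)$ is a function of the image of $f$ in the completion at $\m$. By (L3), outside a set of arbitrarily small measure it is determined modulo a fixed power of $\m$. Under either law, $f$ is asymptotically uniform modulo the product of these powers. So the two means of $\Pi_j$ differ by $o(1)$. The Haar mean is $1$ by (L3), since $p>y_j$.
\end{proof}

\subsection{Proof of Theorem \ref{simple}}
Shrink $\mathcal G$ by a rare set, so that its members are sparse generic elements of $\cW_g$ satisfying Lemmas \ref{large} and \ref{medium}. By \eqref{logs}, on $\mathcal G$ we have
$$\fS(f)=(1+o(1))\,\Pi_j\,\exp\Big(O\Big(\sum_{i\ge j}y_i^{-1/8}Z_i\Big)\Big)$$
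for each fixed $j$. By Lemma \ref{small} and Jensen's inequality, the last factor is $1+O(y_j^{-1/8})$ in $L^4(\mathcal G,\bQ)$. The same estimate bounds $\Pi_j/\Pi_0$ in $L^4$. So $\Pi_j$ and $\fS$ are bounded in $L^2(\mathcal G,\bQ)$, independently of $j$.

Lemma \ref{fixed} now gives $\bE_\bQ[\fS1_{\mathcal G}]=1+O(y_j^{-1/8})+o(1)$. As $j$ is arbitrary, this mean tends to $1$. Since $\fS1_{\mathcal G}\le p^{o(g)}$, the same holds under $\bP$. By \eqref{exact} and Proposition \ref{arch},
$$\sum_{f\in\mathcal G}N(f)=(2+o(1))p^d.$$
The other irreducible $f$ are rare, and contribute $o(p^d)$.

Finally, $f$ is ordinary unless $p\mid f(0)$. This event has $\bQ$-probability $O(1/p)$, so by the $L^2$ bound it contributes $o(p^d)$. \qed

\section{Conclusion}

\subsection{Proof of Theorem \ref{uniform}}
We must show that $A(p,g)=\mathcal M\,Y^{O(g)}$. The upper bound is Proposition \ref{upper}. The lower bound is Proposition \ref{lower} when $p\le\kappa^2g^2$, and Theorem \ref{simple} when $p>\kappa^2g^2$. \qed

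\subsection{Proof of Theorem \ref{threshold}}
By Proposition \ref{upper} and Theorem \ref{uniform}, there is an absolute constant $j_0$ such that almost all ppavs have defect at most $j_0$. We consider only these.

Suppose $p\le(1-\epsilon)\kappa^2g^2$. Theorem \ref{uniform} gives
$$A(p,g)\ge p^d(1-\epsilon)^{-g^2/4}g^{-O(g)}\ge e^{\epsilon g^2/5}p^d.$$
By Proposition \ref{upper}, the ppavs with a simple head are negligible. So for almost all ppavs the head is a power block of degree at least $g-j_0$. This proves (2).

Suppose $p\ge(1+\epsilon)\kappa^2g^2$. The ppavs whose head is a power block number at most
$$p^{d+O(g)}(\kappa^2g^2/p)^{g^2/4}=o(p^d).$$
Those with irreducible $f$ are counted by Theorem \ref{simple}.

It remains to treat $f=f_0f_1$, where $f_0$ is irreducible of degree $g-j$ and $1\le j\le j_0$. There are $p^{O(1)}$ choices of $f_1$, and the automorphism groups have order $O(g^2)$. We have
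$$W(f)=W(f_0)W(f_1)|\Res(f_0,f_1)|\le p^{gj/2+o(g)}W(f_0).$$
By \eqref{series} and \eqref{omega}, $\fS(f)\le p^{o(g)}L(1,\chi_{f_0})$. The second estimate of Theorem \ref{simple}, in dimension $g-j$, gives
$$\sum_{f_0}W(f_0)L(1,\chi_{f_0})\le p^{d-gj+o(g)}.$$
By Proposition \ref{mass}, these $f$ contribute at most $p^{d-g/2+o(g)}$. This proves (1). \qed

\end{document}
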